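\documentclass[12pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pl}{pl}
\DeclareMathOperator{\hgt}{ht}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ka}{\mathfrak a}
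\newcommand{\kg}{\mathfrak g}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Sato--Tate equidistribution in arbitrary weight and level]{Sato--Tate equidistribution for cusp forms on $\GL(n)$ of arbitrary weight and level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Sato--Tate equidistribution of Hecke eigenvalues, with a remainder term, for cusp forms on $\GL(n)$ over $\Q$, $n\ge3$, of arbitrary weight, level and nebentypus. The estimate is uniform in these data and in the position and size of the spectral window. It extends the theorem of Matz and Templier from one-dimensional $\mathrm O(n)$-types to all $\mathrm O(n)$-types, and in their setting it lowers the remainder from $\|\tau\|_1^At^{d-1/2}$ to $\|\tau\|_1t^{d-1}/\log t$. The main local result is a decay estimate for matrix coefficients of unitary representations averaged over a piece of a conjugacy class.
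\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

The Hecke eigenvalues in a natural family of cusp forms are expected to follow a Plancherel measure. Matz and Templier \cite[Thm.~1.1]{MT} proved this for Hecke--Maass forms on $\GL(n)$ with spectral parameter in a dilate $t\Omega$ of a fixed domain. The family has about $t^d$ members, where $d=\frac{n(n+1)}2-1$, and they compute the trace of a Hecke operator $\tau$ on it up to $O(\|\tau\|_1^At^{d-1/2})$. Their forms have level one, and the archimedean component contains a character of $\mathrm O(n)$.

Finis--Matz \cite{FM} lowered the remainder to $O(\|\tau\|_1t^{d-1})$, with an extra factor $(\log t)^2$ if $n=3$. Their work, like that of Lapid--M\"uller \cite{LM} and Finis--Lapid \cite{FL21}, concerns spherical forms of fixed level. Brumley--Mili\'cevi\'c \cite{BM} obtained Weyl laws with a logarithmic saving in the level, again for spherical forms when $n\ge3$. For other $\mathrm O(n)$-types, M\"uller \cite{Mu07,Mu23} proved the Weyl law for each fixed type, without remainder or Hecke operators. The non-spherical results of Ramacher--Wakatsuki \cite{RW} are for compact quotients. The weight aspect was treated by Shin--Templier \cite{ST} for groups with discrete series, which excludes $\GL(n)$ for $n\ge3$.

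In this paper the weight, the level and the spectral window are all arbitrary, and they may vary together.

\subsection{Main result}
Let $G=\GL(n)$, with center $Z$, let $K_\infty=\mathrm O(n)$, and give $K_f=G(\hat\Z)$ volume one. Put $G_\infty=\{g\in G(\R):|\det g|=1\}$. We identify $G(\A)^1$ with $\R_{>0}\backslash G(\A)=G_\infty\times G(\A_f)$ and write $\cX=G(\Q)\backslash G(\A)^1$. The group $W=\mathfrak S_n$ acts on $\ka=\{x\in\R^n:\sum x_i=0\}$, and $\lambda_\pi\in\ka_\CC/W$ denotes the infinitesimal character of $\pi$.

A \emph{weight} is a tuple of integers $\delta=(k_1,\dots,k_r;a)$ with $k_1\ge\dots\ge k_r\ge2$ and $0\le a\le n-2r$. Put
\[
\kappa=\tfrac12(k_1-1,\dots,k_r-1,0,\dots,0,1-k_r,\dots,1-k_1),\qquad
\ka_r=\{x\in\ka: x_i=x_{n+1-i}\text{ for }i\le r\}.
\]
Let $D_k$ be the discrete series of $\GL_2(\R)$ of weight $k$. For $\nu\in\ka_{r,\CC}$, let $I(\delta,\nu)$ be parabolically induced from
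\[
D_{k_i}|\det|^{\nu_i}\quad(i\le r),\qquad \mathrm{sgn}\,|\cdot|^{\nu_i}\quad(r<i\le r+a),\qquad |\cdot|^{\nu_i}\quad(r+a<i\le n-r).
\]
Its infinitesimal character is $\kappa+\nu$. Every cuspidal representation $\pi$ of $G(\A)^1$ has $\pi_\infty\simeq I(\delta,\nu_\pi)$ for a unique weight $\delta$, and to prescribe $\delta$ is to prescribe the lowest $K_\infty$-type \cite{Vo}. Let $\Pi_\delta$ be the set of cuspidal representations of weight $\delta$.

Let $q\ge1$, and let $\omega$ be a Hecke character of finite order, of conductor dividing $q$, with $\omega_\infty(-1)=(-1)^{k_1+\dots+k_r+a}$. Let $K_0(q)$ be the subgroup of $K_q=\prod_{p\mid q}G(\Z_p)$ with last row $(0,\dots,0,*)$ modulo $q$, and let $V_q$ be its index. Put $e_{q,\omega}(k)=V_q\,\omega(k_{nn})^{-1}$ for $k\in K_0(q)$, and extend by zero. A \emph{Hecke operator} is a compactly supported spherical function $\tau$ on $G(\A_f^q)$, where $\A_f^q$ denotes the finite adeles away from $q$. We write
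\[
\tau_{q,\omega}=\tau\otimes e_{q,\omega},\qquad \pl_\omega(\tau)=\int_{Z(\A_f^q)}\omega(z)\tau(z)\,dz,
\]
the units having volume one. Thus $\tr\pi_f(\tau_{q,\omega})$ is the Hecke eigenvalue of $\pi$ times the dimension $d_\pi$ of its space of vectors of level $q$ and nebentypus $\omega$.

Finally let $\nu_0\in i\ka_r$, $\Omega\subset i\ka_r$ and $t\ge1$. With $\mu_{\pl}$ the Plancherel measure of $G_\infty$, put
\begin{gather*}
\lambda_0=\kappa+\nu_0,\qquad T=2+\|\lambda_0\|,\qquad T_*=T+t,\\
\Lambda=2\vol(\cX)V_q\;\mu_{\pl}\{I(\delta,\nu):\nu\in i\ka_r,\ \kappa+\nu\in W(\lambda_0+t\Omega)\}.
\end{gather*}

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $0\le r\le n/2$, and let $\Omega\subset i\ka_r$ be a non-empty bounded open set with piecewise $C^2$ boundary. If $(n,r)\ne(3,1)$, then for all $\delta=(k_1,\dots,k_r;a)$ and all $\nu_0,t,q,\omega,\tau$ as above,
\[
\Biggl|\sum_{\substack{\pi\in\Pi_\delta\\ \lambda_\pi\in W(\lambda_0+t\Omega)}}\tr\pi_f(\tau_{q,\omega})-\Lambda\pl_\omega(\tau)\Biggr|
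\le c\,\|\tau\|_1\frac{\Lambda}{t\log(qT_*)},
\]
where $c$ depends only on $n$ and $\Omega$. If $(n,r)=(3,1)$, the left-hand side is
\[
\ll_{\Omega,\eps}\|\tau\|_1\Lambda\Bigl(\frac1{t\log(qT_*)}+(qT_*)^{-1+\eps}\Bigr).
\]
\end{theorem}

\begin{example}
Take $\omega=1$ and fix a prime $p\nmid q$. By the Stone--Weierstrass theorem, the Satake parameters at $p$, counted with multiplicity $d_\pi$, equidistribute for the unramified Plancherel measure of $\mathrm{PGL}_n(\Q_p)$ whenever $qT_*\to\infty$. In particular we may keep $t=q=1$ and $\nu_0=0$, and let only the weight grow.
\end{example}

\begin{remark}
The extra term for $(n,r)=(3,1)$ matters only when $t\ge(qT_*)^{1-2\eps}$, and we do not know whether it can be removed. As in \cite{MT}, the families are defined by a $K_\infty$-type and the infinitesimal character. We do not separate the finitely many representations of $G_\infty$ for which both of these agree.
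\end{remark}

\subsection{Hecke--Maass forms}
Take $r=0$, $q=1$, $\nu_0=0$ and a $W$-invariant $\Omega\subset i\ka$. For $a=0$ the quantity $\Lambda$ is the function $\Lambda_\Omega(t)\asymp t^d$ of \cite{MT}. The theorem of Matz and Templier then takes the following form.

\begin{corollary}\label{cor:types}
Let $n\ge3$, and let $\sigma$ be any irreducible representation of $\mathrm O(n)/\{\pm1\}$. For $t\ge2$,
\[
\sum_{\substack{\pi\ \mathrm{cuspidal}\\ \lambda_\pi\in t\Omega}}\frac{\dim(\pi_\infty\otimes\sigma)^{K_\infty}}{\dim\sigma}\tr\pi_f(\tau)
=\Lambda_\Omega(t)\sum_{\gamma\in Z(\Q)/\{\pm1\}}\tau(\gamma)+O_{n,\Omega}\Bigl(\|\tau\|_1\frac{t^{d-1}}{\log t}\Bigr).
\]
\end{corollary}

\subsection{Smooth windows}
The remainder in Theorem~\ref{thm:main} comes from the sharp cutoff. For a smooth window of bounded size we save a power. Let $W_\kappa=\{w\in W:w\kappa=\kappa,\ w\ka_r=\ka_r\}$, and write $\hat h(\nu)=\int h(x)e^{\langle\nu,x\rangle}dx$ for the Laplace transform.

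\begin{theorem}\label{thm:local}
Let $n\ge3$, $\eta>0$ and $h\in C_c^\infty(\ka_r)$. Suppose that the coordinates of $\lambda_0$ are at mutual distance at least $\eta T$, and put $h_0(\nu)=\sum_{w\in W_\kappa}\hat h(w\nu-\nu_0)$. Then, with $\mu_\delta$ the Plancherel measure \eqref{eq:planch},
\begin{multline*}
\sum_{\pi\in\Pi_\delta}h_0(\nu_\pi)\tr\pi_f(\tau_{q,\omega})-2\vol(\cX)V_q\pl_\omega(\tau)\int h_0\,d\mu_\delta\\
\ll_{h,\eta,\eps,N}\|\tau\|_1V_qT^{\frac{n(n-1)}2}\bigl((qT^{n-1})^{-1+\eps}+T^{-N}\bigr).
\end{multline*}
The term $T^{-N}$ can be omitted if $r=0$.
\end{theorem}

In this range the bound for spherical functions in \cite{FM} saves $T^{(n-1)/2}$, so the exponent is doubled.

\subsection{Averages of matrix coefficients}
Let $\|\cdot\|$ be the operator norm on $M_n(\R)$, and the largest absolute value of an entry on $M_n(\Q_p)$. The distance from $g\in G(\Q_v)$ to the center is
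\[
\theta_v(g)=\min_{z\in\Q_v}\|g-z\|/\|g\|\in[0,1].
\]
For $\lambda\in\ka_\CC$ and $1\le b<n$ put
\[
\Delta_b(\lambda)=1+\min_{|J|=b+1}\ \max_{i,j\in J}|\lambda_i-\lambda_j|.
\]
We write $\|\sigma\|$ for the norm of the highest weight of a $K_\infty$-type $\sigma$. Fix a non-negative $\psi\in C_c^\infty(G(\R))$ of integral one.

\begin{theorem}\label{thm:coeff}
There is $C_0=C_0(n)\ge n$ with the following property. Let $\pi$ be an irreducible unitary representation of $G_\infty$, let $e$ be a unit vector of $K_\infty$-type $\sigma$, and let $T\ge2+\|\lambda_\pi\|+\|\sigma\|$. For $g\in G_\infty$ and $1\le b<n$,
\[
\int\psi(y)\langle\pi(y^{-1}gy)e,e\rangle\,dy
\ll_{\psi,\eps}T^\eps\Bigl(\frac{\|g\|\|g^{-1}\|\,T}{\Delta_b(\lambda_\pi)}\Bigr)^{C_0}\bigl(1+T\theta_\infty(g)\bigr)^{b-n}.
\]
\end{theorem}

The proof uses microlocalized vectors in the sense of Nelson--Venkatesh \cite{NV} and needs no model of $\pi$. Pointwise decay of generalized spherical functions away from $K_\infty$ is studied in \cite{BHMM}.

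\subsection{Main ideas for the proof of Theorem~\ref{thm:main}}
We follow the scheme of \cite{DKV,LM}, with test functions whose support grows logarithmically, as in \cite{Be,BM}. There are three further steps.

(i) We isolate the weight $\delta$ by a combination of lowest $K_\infty$-types, using the triangularity which underlies \cite{CD}. The coefficients may be exponentially large. An exponential factor in an Arthur multiplier compensates for this, and gives bounds uniform in $\delta$.

(ii) We average the test function over a small set of conjugations. This does not change its cuspidal trace, and by Theorem~\ref{thm:coeff} the average is small away from the center.

(iii) As in \cite{FM}, we replace the geometric side by a truncated integral of the kernel. Elements close to the center are then moved away from it by conjugation. The same argument works at $\infty$ and at the primes dividing $q$.

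The spectral side is bounded by induction on $n$, as in \cite{LM,BM}.

\subsection{Convention}
The letter $C$ denotes constants depending only on $n$, which may change from line to line. Implied constants may depend on $n$, on $\Omega$, on fixed auxiliary functions, on an arbitrarily small $\eps>0$ and on an arbitrarily large $N$. In Sections \ref{sec:prelim}--\ref{sec:spec} we allow $n=2$.

\part{Local theory: Test functions and matrix coefficients}

\section{Preliminaries}\label{sec:prelim}

\subsection{The unitary dual}
Call the indices $i$ and $n+1-i$ \emph{paired} if $i\le r$. If $i\ne j$ are not paired, then $x_i-x_j$ is a non-zero linear form on $\ka_r$. Let $\cL\subset i\ka_r$ be the union of the corresponding hyperplanes. Put $\ell=\dim\ka_r=n-1-r$, and write $\nu'=i\Im\nu$.

We use the following standard facts \cite{Kn,Vo}. The irreducible tempered representations of $G_\infty$ are the $I(\delta,\nu)$ with $\nu\in i\ka_r$. Every irreducible unitary representation $\pi$ is a subquotient of some $I(\delta,\nu)$ with $\|\Re\nu\|\le n^2$, and $-\overline{\lambda_\pi}\in W\lambda_\pi$. If $\pi\in\Pi_\delta$, then $|\Re\nu_{\pi,i}|<\frac12$, and $\Re\nu_\pi\ne0$ implies $\nu_\pi'\in\cL$. The Plancherel formula is
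\[
f(g)=\sum_\delta\int_{i\ka_r}\tr\bigl(\pi(f)\pi(g)^{-1}\bigr)\,d\mu_\delta(\nu),\qquad \pi=I(\delta,\nu),
\]
where, with $\lambda=\kappa+\nu$,
\begin{equation}\label{eq:planch}
d\mu_\delta(\nu)=\frac{c_{n,r}}{|W_\delta|}\prod_{i<j}|\lambda_i-\lambda_j|\prod_{r<i<j\le n-r}\Bigl(\tanh\frac{\pi|\nu_i-\nu_j|}2\Bigr)^{\pm1}d\nu.
\end{equation}
Here $W_\delta$ is the group permuting equal inducing factors at $\nu=0$, and the exponent is $+1$ exactly when the two characters have the same parity. The density is $O(\beta(\lambda))$, where
\begin{equation}\label{eq:beta}
\beta(\lambda)=\prod_{i<j}(1+|\lambda_i-\lambda_j|)\qquad\text{satisfies}\qquad\beta(\lambda+\mu)\ll\beta(\lambda)(1+\|\mu\|)^C.
\end{equation}

Let $\kg=M_n(\R)$, and extend representations of $G_\infty$ trivially across $\R_{>0}$. A unit vector $e$ of $K_\infty$-type $\sigma$ in an irreducible unitary $\pi$ is an eigenvector of the Nelson Laplacian. Nelson's inequality \cite[\S6]{Ne} therefore gives, for $Y_i\in\kg$ of norm at most one,
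\begin{equation}\label{eq:nelson}
\|\pi(Y_1)\cdots\pi(Y_k)e\|\ll_k(1+\|\lambda_\pi\|+\|\sigma\|)^k.
\end{equation}

\subsection{Lowest $K_\infty$-types}
The lowest $K_\infty$-type $\sigma_\delta$ of $I(\delta,\nu)$ has highest weight
\[
\mu=(k_1,\dots,k_r,1,\dots,1,0,\dots,0)\in\Z^{\lfloor n/2\rfloor},
\]
with $\min(a,n-2r-a)$ entries equal to one. Its $(k_1,\dots,k_r)$-eigenspace for $\SO(2)^r$ is the $\mathrm O(n-2r)$-module $\wedge^a\CC^{n-2r}$.

We denote further weights by $\delta_1,\delta_2$, with corresponding vectors $\kappa^1,\kappa^2$. Let $[\delta_1:\delta]$ be the multiplicity of $\sigma_\delta$ in $I(\delta_1,\nu)$. Write $\kappa^1\preceq\kappa$ if the partial sums of $\kappa-\kappa^1$ are non-negative, that is, if $\kappa^1$ lies in the convex hull of $W\kappa$. Let $\hgt(x)$ be the sum of the partial sums of $x$. If $\kappa^1\preceq\kappa$, then $\hgt(\kappa-\kappa^1)\in\frac12\Z$ and $\hgt(\kappa-\kappa^1)\asymp\|\kappa-\kappa^1\|$.

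\begin{lemma}\label{lem:types}
If $[\delta_1:\delta]\ne0$, then $\kappa^1\preceq\kappa$ and $[\delta_1:\delta]\ll(1+\|\kappa-\kappa^1\|)^C$. If $\kappa^1=\kappa$, then $[\delta_1:\delta]$ is $1$ for $\delta_1=\delta$ and $0$ otherwise.
\end{lemma}

\begin{proof}
Let $\delta_1=(k_1',\dots,k'_{r'};a')$. By Frobenius reciprocity, $[\delta_1:\delta]$ is the dimension of the subspace of $\sigma_\delta$ on which $\SO(2)^{r'}$ has weights $m_i\in k_i'+2\Z_{\ge0}$ and $\mathrm O(1)^{n-2r'}$ acts by a fixed character with $a'$ non-trivial components. If this subspace is non-zero, then for $j\le r'$,
\[
\sum_{i\le j}(k_i'-1)\le\sum_{i\le j}(m_i-1)\le\sum_{i\le j}(\mu_i-1)\le2\sum_{i\le j}\kappa_i.
\]
By the symmetry of $\kappa$ and $\kappa^1$, this gives $\kappa^1\preceq\kappa$. If $\kappa^1=\kappa$, it forces $m_i=k_i$ for $i\le r$. The last assertion follows, since $\wedge^a\CC^{n-2r}$ is the multiplicity-free sum of the characters with $a$ non-trivial components.

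For the upper bound, extend $k'$ by zeros. A weight $m\in\Z^{\lfloor n/2\rfloor}$ of $\sigma_\delta$ with $m_i\ge k_i'$ for $i\le r'$ satisfies, in the $\ell^1$-norm,
\[
|m-k'|=|m|-|k'|\le|\mu-k'|\ll1+\|\kappa-\kappa^1\|.
\]
So $|m-\mu|\ll1+\|\kappa-\kappa^1\|$, and there are polynomially many such $m$. By the Poincar\'e--Birkhoff--Witt theorem, the multiplicity of $m$ is polynomially bounded in the height of $\mu-m$ with respect to the roots of $\SO(n)$. (If $\sigma_\delta|_{\SO(n)}$ has two constituents, their highest weights have the same height.)
\end{proof}

\begin{lemma}\label{lem:invert}
There is $b_0=b_0(n)>0$ such that $[\delta_2:\delta_1]\le e^{b_0\hgt(\kappa^1-\kappa^2)}$ for all $\delta_1,\delta_2$, and such that for every $\delta$ there are numbers $c(\delta_1)$, supported on $\kappa^1\preceq\kappa$, with
\[
\sum_{\delta_1}[\delta_2:\delta_1]\,c(\delta_1)=\mathbf 1_{\delta_2=\delta},\qquad
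\sum_{\delta_1}|c(\delta_1)|\,e^{-b_0\hgt(\kappa-\kappa^1)}\le2.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:types} we can choose $b_0$ so that
$\sum_{\delta_2\ne\delta_1}[\delta_2:\delta_1]e^{-b_0\hgt(\kappa^1-\kappa^2)}\le\frac12$
for every $\delta_1$. Consider the finite matrix $([\delta_2:\delta_1])$ indexed by $\kappa^1,\kappa^2\preceq\kappa$. For the weighted $\ell^1$-norm in the statement, it differs from the identity by an operator of norm at most $\frac12$. Its inverse therefore has norm at most $2$.
\end{proof}

\section{Archimedean test functions}\label{sec:test}

\subsection{Adapted multipliers}
Fix $R_0\ge1$ with $R_0\|x\|\ge b_0\hgt(x)$ for all $x\in\ka$, and let $R\ge R_0$. Put
\[
D(\lambda)=1+\dist(\lambda,W\lambda_0),\qquad B_R=\{g\in G_\infty:\|g\|,\|g^{-1}\|\le e^R\}.
\]
Let $m$ be the Laplace transform of a smooth $W$-invariant function on $\ka$ supported in the ball of radius $CR$. We call $m$ \emph{adapted} to $(\delta,\nu_0,R)$ if
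\begin{equation}\label{eq:adapted}
m(x+\nu)\ll_N e^{CR}e^{-R_0\dist(x,W\kappa)}D(x+\nu)^{-N}
\end{equation}
for all $N$, all $x$ in the convex hull of $W\kappa$, and all $\nu\in\ka_\CC$ with $\|\Re\nu\|\le n^2$. Estimates for adapted $m$ will depend on $m$ only through the constants in this definition. The class is stable under sums, products and $m\mapsto m^*$, where $m^*(\lambda)=\overline{m(-\bar\lambda)}$.

\begin{proposition}\label{prop:test}
For adapted $m$ there is a smooth function $f$ supported in $B_{CR}$ with the following properties.

(i) If $\pi=I(\delta_1,\nu)$ is irreducible, then $\tr\pi(f)=\mathbf 1_{\delta_1=\delta}\,m(\lambda_\pi)$.

(ii) If $\pi$ is irreducible and unitary, then $\pi(f)$ acts on each isotypic subspace $\pi^\sigma$ by a scalar $c_\sigma(\pi)$, and
\[
|c_\sigma(\pi)|\dim\pi^\sigma\ll_N b_\sigma\, e^{CR}D(\lambda_\pi)^{-N}.
\]
The numbers $b_\sigma\ge0$ are independent of $\pi$, have sum at most $2$, and vanish unless $\|\sigma\|\ll T$.
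\end{proposition}

\begin{proof}
Arthur's multiplier theorem (\cite[Thm.~III.4.2]{Ar83}, \cite[\S20]{Ar05}) attaches to a smooth $K_\infty$-finite $\varphi$ supported in $B_1$ a smooth $K_\infty$-finite $\varphi_m$ supported in $B_{CR}$, with $\pi(\varphi_m)=m(\lambda_\pi)\pi(\varphi)$ for all irreducible admissible $\pi$. Let $\varphi$ run through an approximate identity, projected on both sides so that $\pi(\varphi)$ tends boundedly to the projection $E_\sigma$ onto $\pi^\sigma$. Since $m$ decays rapidly in vertical strips, the Plancherel formula and \eqref{eq:nelson} show that $\varphi_m$ converges in $C^\infty$. The limit $f_\sigma$ satisfies $\pi(f_\sigma)=m(\lambda_\pi)E_\sigma$. Put
\[
f=\sum_{\delta_1}c(\delta_1)\frac{f_{\sigma_{\delta_1}}}{\dim\sigma_{\delta_1}},\qquad b_{\sigma_{\delta_1}}=|c(\delta_1)|e^{-b_0\hgt(\kappa-\kappa^1)}.
\]
Then (i) is Lemma~\ref{lem:invert}. For (ii), let $\pi$ be a subquotient of $I(\delta_2,\nu)$ with $\|\Re\nu\|\le n^2$, and let $\sigma=\sigma_{\delta_1}$. The left-hand side is at most $|c(\delta_1)|\,[\delta_2:\delta_1]\,|m(\kappa^2+\nu)|$, which vanishes unless $\kappa^2\preceq\kappa^1\preceq\kappa$. Since $\kappa^2$ and $\kappa$ are dominant, $R_0\dist(\kappa^2,W\kappa)\ge b_0\hgt(\kappa-\kappa^2)$. Now apply \eqref{eq:adapted} and Lemma~\ref{lem:invert}.
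\end{proof}

\subsection{A family of multipliers}\label{sub:family}
Define $H\in\ka$ by
\[
H_i=\#\{j:\kappa_j<\kappa_i\}-\#\{j:\kappa_j>\kappa_i\}.
\]
Both $H$ and $\kappa$ are orthogonal to $\ka_r$. Up to a constant vector, $\kappa$ is a non-negative combination of the indicator functions of the sets $\{i:\kappa_i\ge c\}$. Hence $\kappa-w\kappa$ is a non-negative combination of the roots $e_i-e_j$ with $\kappa_i>\kappa_j$. For these roots $H_i-H_j\ge2$. It follows that
\begin{equation}\label{eq:convex}
\langle\kappa-x,H\rangle\ge\|\kappa-x\|\quad\text{for $x$ in the convex hull of }W\kappa.
\end{equation}
Let $P_\kappa(\zeta)$ be the product of $1-\langle\zeta,w\kappa-\kappa\rangle/\|w\kappa-\kappa\|^2$ over all $w\in W$ with $w\ka_r=\ka_r$ and $w\kappa\ne\kappa$. These vectors $w\kappa-\kappa$ are orthogonal to $\ka_r$ and have norm at least $\frac12$. So $P_\kappa$ has bounded degree and bounded coefficients.

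Fix $\alpha\in C_c^\infty(\ka)$ supported in the unit ball, and put
\[
\Phi(\lambda)=e^{3R\langle\zeta,H\rangle}P_\kappa(\zeta)\,\hat\alpha(R\zeta)\quad\text{with }\zeta=\lambda-\lambda_0,\qquad
m_{j,\nu_0}(\lambda)=\sum_{w\in W}\Phi(w\lambda)^j.
\]
For $\nu\in\ka_{r,\CC}$ we have
\begin{equation}\label{eq:values}
\Phi(w(\kappa+\nu))=\begin{cases}\hat\alpha(R(w\nu-\nu_0))&\text{if }w\in W_\kappa,\\0&\text{if }w\notin W_\kappa\text{ and }w\ka_r=\ka_r.\end{cases}
\end{equation}
By \eqref{eq:convex} and the Paley--Wiener estimate there is $C_1=C_1(n)\ge1$ such that
\begin{equation}\label{eq:Phi}
\Phi(x+\nu)\ll_N e^{C_1R\|\Re\nu\|-2R\|x-\kappa\|}\bigl(1+R\|\nu'-\nu_0\|\bigr)^{-N}
\end{equation}
for $x$ in the convex hull of $W\kappa$ and $\nu\in\ka_\CC$. Therefore $m_{j,\nu_0}$ is adapted for $1\le j\le n!$, with constants independent of $\delta$, $\nu_0$ and $R$.

\section{Bounds for averaged matrix coefficients}\label{sec:coeff}

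\subsection{Almost commuting matrices}

\begin{lemma}\label{lem:volume}
Let $\xi,X\in\kg$ with $\|\xi\|\le1$, $\|X\|=1$ and $\tr X=0$. Let $\Delta$ be the least diameter of $b+1$ eigenvalues of $\xi$, counted with multiplicity. If $\Delta>0$, then for all $\eta>0$,
\[
\vol\{y\in\operatorname{supp}\psi:\|[\xi,y^{-1}Xy]\|\le\eta\}\ll\Delta^{-C}\eta^{2(n-b)}.
\]
\end{lemma}

\begin{proof}
Put $\Psi(y)=[\xi,y^{-1}Xy]$. We first show that $d\Psi$ has rank at least $2(n-b)$ at every zero of $\Psi$. There $X'=y^{-1}Xy$ commutes with $\xi$, and $d\Psi$ has the rank of $\operatorname{ad}\xi\circ\operatorname{ad}X'$. The generalized eigenspaces $V_i\subset\CC^n$ of $\xi$ have dimension at most $b$ and are stable under $X'$. The map $\operatorname{ad}\xi$ is invertible on $\bigoplus_{i\ne j}\operatorname{Hom}(V_i,V_j)$, so it suffices to bound the rank of $\operatorname{ad}X'$ on this space.

If $X'$ is scalar on each $V_i$, this rank is at least $2(n-1)$, because $X'$ is not scalar. Otherwise let $X'|_{V_i}$ be non-scalar, and triangularize $X'$ on $V'=\bigoplus_{j\ne i}V_j$. On each of $\operatorname{Hom}(V',V_i)$ and $\operatorname{Hom}(V_i,V')$, the map $\operatorname{ad}X'$ is block triangular with $\dim V'\ge n-b$ non-zero diagonal blocks. This proves the claim.

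Let $J(y)$ be the largest absolute value of a minor of order $2(n-b)$ of $d\Psi$, in matrix coordinates. Let $(\xi,X,y)$ vary over a compact semialgebraic set, allowing $\Delta=0$. We have shown that $J+\|\Psi\|=0$ implies $\Delta=0$. The \L{}ojasiewicz inequality \cite[Cor.~2.6.7]{BCR} gives $J+\|\Psi\|\ge2c\Delta^C$ for some $c>0$.

The lemma is trivial if $\eta>c\Delta^C$. Otherwise some minor is at least $c\Delta^C$ in absolute value at each point of the set. For each minor, freeze the remaining variables. This gives a rational map of bounded degree from $\R^{2(n-b)}$ to itself, and by B\'ezout's theorem its fibers have $O(1)$ non-degenerate points. The change of variables formula and Fubini's theorem give the bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coeff}}
We may assume $\theta=\theta_\infty(g)>0$. Put
\[
L=\|g\|\|g^{-1}\|,\quad Q=T^\eps,\quad U=QT,\quad\hbar=(\theta U)^{-1/2},\quad\varrho=\theta\hbar,\quad g_y=y^{-1}gy.
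\]
Then $\hbar\ge U^{-1/2}$, $1/\varrho=U\hbar$ and $\varrho^2U\le1$. It is enough to bound the integral by
\begin{equation}\label{eq:goal}
(QLU/\Delta_b(\lambda_\pi))^C\,\hbar^{2(n-b)}.
\end{equation}
The integral is at most $1$, so we may assume that
\begin{equation}\label{eq:wlog}
(Q\hbar)^{1/n}\le c\,\Delta_b(\lambda_\pi)/U
\end{equation}
for a small constant $c$. In particular $Q\hbar\le1$. A quantity is called \emph{negligible} if it is $O(T^{-N})$ for every $N$. For $\xi,Y\in\kg$ we write $\xi(Y)=\tr(\xi Y)$.

\smallskip
\emph{Step 1: wave packets.} Fix $\phi\in C_c^\infty(\kg)$ with small support and $\phi(0)=1$, and put
\[
e_\xi=\int_\kg\phi(X)e^{-i\varrho\xi(X)}\pi(\exp\varrho X)e\,dX.
\]
Let $d\xi$ be $(\varrho/2\pi)^{n^2}$ times Lebesgue measure. Fourier inversion and Parseval's formula give
\begin{equation}\label{eq:frame}
e=\int e_\xi\,d\xi,\qquad\int\|e_\xi\|^2d\xi=\|\phi\|_2^2.
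\end{equation}
By \eqref{eq:nelson}, $\|e_\xi\|\ll_k((T+1/\varrho)/\|\xi\|)^k$. Since $T+1/\varrho\le2U/Q$, the range $\|\xi\|>U$ is negligible, and we discard it. The remaining range has measure $O(U^{n^2})$. On it we have
\begin{equation}\label{eq:quasi}
\Bigl\|\prod_{j=1}^k\bigl(\pi(Y_j)-i\xi(Y_j)\bigr)e_\xi\Bigr\|\ll_k\varrho^{-k}\prod_{j=1}^k\|Y_j\|.
\end{equation}
Indeed, $\pi(Y)$ acts on the function $X\mapsto\pi(\exp\varrho X)e$ as the vector field $\varrho^{-1}V(\varrho X)$, where $V$ is smooth and $V(0)=Y$. After an integration by parts, $\pi(Y)-i\xi(Y)$ replaces $\phi$ by
\[
\varrho^{-1}\bigl(-\operatorname{div}(V(\varrho X)\phi)+i\varrho\,\xi(V(\varrho X)-Y)\,\phi\bigr).
\]
For $\|Y\|\le1$ the function in parentheses is bounded in $C_c^\infty(\kg)$, because $\varrho^2U\le1$. Iteration gives \eqref{eq:quasi}.

\smallskip
\emph{Step 2: the eigenvalues of $\xi$.} For $1\le j\le n$, the central element $z_j=\sum E_{i_1i_2}E_{i_2i_3}\cdots E_{i_ji_1}$ of the enveloping algebra acts by a scalar $\sum_l\lambda_{\pi,l}^j+O(U^{j-1})$. On the other hand, $\pi(z_j)-\tr((i\xi)^j)$ is a sum of products of $l\ge1$ operators $\pi(E)-i\xi(E)$, with coefficients $O(U^{j-l})$. By \eqref{eq:quasi},
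\[
\bigl|\pi(z_j)-\tr((i\xi)^j)\bigr|^k\|e_\xi\|\ll_k(U^j\hbar)^k.
\]
So $e_\xi$ is negligible unless the first $n$ power sums of $\lambda_\pi/U$ and of the eigenvalues of $i\xi/U$ agree up to $O(Q\hbar)$. In that case the two multisets agree up to $O((Q\hbar)^{1/n})$. By \eqref{eq:wlog}, we may thus restrict to those $\xi$ for which $\xi/U$ has $\Delta\gg\Delta_b(\lambda_\pi)/U$ in Lemma~\ref{lem:volume}.

\smallskip
\emph{Step 3: integration by parts in $y$.} Put $F(y)=\langle\pi(g_y)e_\xi,e\rangle$, and regard a unit vector $Y\in\kg$ as a left-invariant vector field. Then
\[
YF(y)=\langle\pi(g_y)\pi(A_y)e_\xi,e\rangle,\qquad A_y=Y-g_y^{-1}Yg_y=g_y^{-1}[g_y,Y].
\]
The commutator is unchanged if a scalar is subtracted from $g$. Hence $A_y$ and all its derivatives in $y$ are $O(L\theta)$.

Decompose $\psi$ by a smooth partition of unity at scale $\hbar$. Let $\psi_0$ be a piece supported within $O(\hbar)$ of $y_0$, and put $s=\xi(A_{y_0})$. Then $(Y-is)^kF$ is a sum of terms $\langle\pi(g_y)B_1\cdots B_le_\xi,e\rangle$. Each $B$ is either $\pi(A_y)-is$, to which we give degree one, or $\pi(Y^jA_y)$ with $j\ge1$, to which we give degree $j+1$. The total degree is $k$.

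Write each $B$ as a scalar plus an operator of the kind in \eqref{eq:quasi}. A factor of the first type then costs $O(L\theta/\varrho+L\theta\hbar U)=O(L/\hbar)$. A factor of the second type costs $O(L\theta U)=O(L/\hbar^2)$. Thus $(Y-is)^kF\ll_k(L/\hbar)^k$ on the support of $\psi_0$. Expanding $(is)^k=(Y-(Y-is))^k$ and moving the powers of $Y$ onto $\psi_0$, we get
\[
\int\psi_0F\ll_k\hbar^{n^2}\bigl(L/(\hbar|s|)\bigr)^k.
\]
Now $s=(\xi-g_{y_0}\xi g_{y_0}^{-1})(Y)$, and $Y$ is arbitrary. So the pieces with $\|\xi-g_{y_0}\xi g_{y_0}^{-1}\|\ge QL/\hbar$ are negligible. On each piece $g_y\xi g_y^{-1}$ varies by $O(L\theta\hbar U)=O(L/\hbar)$. We may therefore restrict $y$ to
\[
\mathcal Y_\xi=\{y\in\operatorname{supp}\psi:\|\xi-g_y\xi g_y^{-1}\|\ll QL/\hbar\}.
\]
Let $X$ be the traceless part of $g$, which has norm at least $\theta\|g\|$, rescaled to norm one. On $\mathcal Y_\xi$ we have $\|[\xi/U,y^{-1}Xy]\|\ll QL/(\hbar\theta U)=QL\hbar$. By Step 2 and Lemma~\ref{lem:volume}, $\vol(\mathcal Y_\xi)$ is bounded by \eqref{eq:goal}.

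\smallskip
\emph{Step 4: almost orthogonality.} The vector $\pi(g_y)e_\xi$ satisfies \eqref{eq:quasi} with $g_y\xi g_y^{-1}$ in place of $\xi$ and $L/\varrho$ in place of $1/\varrho$. Since $\pi(Y)$ is skew-symmetric, the binomial theorem gives
\[
\|\xi_1-g_y\xi g_y^{-1}\|^k\,|\langle\pi(g_y)e_\xi,e_{\xi_1}\rangle|\ll_k(L/\varrho)^k.
\]
For $y\in\mathcal Y_\xi$ the inner product is therefore negligible unless $\|\xi_1-\xi\|\ll QL/\varrho$, because $\varrho\le\hbar$. Up to a negligible error, the integral in the theorem is thus
\[
\ll\sup_\xi\vol(\mathcal Y_\xi)\iint_{\|\xi_1-\xi\|\ll QL/\varrho}\|e_\xi\|\|e_{\xi_1}\|\,d\xi\,d\xi_1
\ll(QL)^{n^2}\sup_\xi\vol(\mathcal Y_\xi),
\]
by Cauchy--Schwarz and \eqref{eq:frame}. The supremum is over the $\xi$ retained in Step 2. This proves the bound \eqref{eq:goal}.\qed

\subsection{The averaged test function}
For $\lambda\in\ka_\CC$ put
\[
\cS(\lambda)=\min_{1\le b<n}\Bigl(\frac{2+\|\lambda\|}{\Delta_b(\lambda)}\Bigr)^{C_0}(2+\|\lambda\|)^{b-n}.
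\]
Since the coordinates of $\lambda$ have sum zero, $\Delta_{n-1}(\lambda)\asymp2+\|\lambda\|$. Hence
\begin{equation}\label{eq:S}
(2+\|\lambda\|)^{1-n}\ll\cS(\lambda)\ll(2+\|\lambda\|)^{-1}.
\end{equation}

\begin{corollary}\label{cor:ftilde}
Let $f$ be as in Proposition~\ref{prop:test}, and put $\tilde f(g)=\int\psi(y)f(y^{-1}gy)\,dy$. Then $\tilde f$ is supported in $B_{CR}$, its derivatives of order $k$ are $O_k(e^{CR}T^{C+k})$, and
\[
\tilde f(g)\ll e^{CR}T^\eps\beta(\lambda_0)\cS(\lambda_0)\,\theta_\infty(g)^{1-n+\eps}.
\]
\end{corollary}

\begin{proof}
Insert the Plancherel formula for $f$. By \eqref{eq:beta}, the tempered $\pi$ with $D(\lambda_\pi)\le x$ have measure $O(x^C\beta(\lambda_0))$. So the bound for left-invariant derivatives follows from Proposition~\ref{prop:test}(ii) and \eqref{eq:nelson}. For the last bound, apply Theorem~\ref{thm:coeff} with $CTD(\lambda_\pi)$ in place of $T$, and note that $\Delta_b(\lambda_\pi)\gg\Delta_b(\lambda_0)/D(\lambda_\pi)$. The powers of $D(\lambda_\pi)$ are absorbed by Proposition~\ref{prop:test}(ii). Finally, $(1+T\theta)^{b-n}\le T^{b-n+\eps}\theta^{1-n+\eps}$ for $0<\theta\le1$.
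\end{proof}

\part{Global theory: Traces of Hecke operators}

\section{Setup for the trace formula}\label{sec:setup}

Let $J(F)$ be Arthur's non-invariant distribution, for $F\in C_c^\infty(G(\A)^1)$ bi-invariant under the principal congruence subgroup $K(q)$. We use three known results about it.

\smallskip
\noindent\textbf{(A)} For large $u$, let $\cX_u\subset\cX$ be Arthur's truncated set with parameter $u\rho^\vee$. It is the image of the points $x$ of a Siegel set with $\varpi(H_0(x))\le u\varpi(\rho^\vee)$ for all fundamental weights $\varpi$. Here $H_0$ is the Iwasawa projection and $\rho^\vee$ is the half-sum of the positive coroots. There is a polynomial $J^u(F)$ in $u$, of degree less than $n$, with $J^0(F)=J(F)$ and
\[
J^u(F)-\int_{\cX_u}\sum_{\gamma\in G(\Q)}F(x^{-1}\gamma x)\,dx\ll q^Ce^{-u/2}\|F\|_{(C)}.
\]
Here $\|F\|_{(C)}$ is the sum of the $L^1$-norms of the derivatives of $F$ of order at most $C$. This is \cite[Thm.~5.1]{FL16}, which includes the polynomial dependence on the level.

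\smallskip
\noindent\textbf{(B)} By \cite[Cor.~1]{FLM11}, $J(F)$ is the trace of $F$ on the discrete spectrum plus a fixed finite linear combination of terms
\begin{equation}\label{eq:spec}
\sum_{\pi_M}\int_{i\ka_L}\tr\bigl(\cM(s)M_wI_{\pi_M}(s,F)\bigr)\,ds.
\end{equation}
Here $M\subseteq L$ are Levi subgroups with $M\ne G$, and $\ka_L\subset\ka$ is the part central in $L$. The sum is over the discrete automorphic representations of $M(\A)^1$ fixed by a Weyl element $w$. The induced representations $I_{\pi_M}(s)$ act on a space independent of $s$. The operators $\cM(s)$ and $M_w$ commute with $K_\infty K_f$, and $M_w$ is unitary. The operator $\cM(s)$ is a product of unitary operators and of first derivatives of $\dim\ka_L$ rank one intertwining operators, evaluated at linearly independent coordinates of $s$.

\smallskip
\noindent\textbf{(C)} Let $\|\cM(s)\|_\sigma$ be the norm of $\cM(s)$ on the $K(q)$-fixed vectors of $K_\infty$-type $\sigma$. For $s_0\in i\ka_L$,
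\[
\int_{\|s-s_0\|\le1}\|\cM(s)\|_\sigma\,ds\ll\bigl(\log(2+q+\|\sigma\|+\|\lambda_{\pi_M}\|+\|s_0\|)\bigr)^{n}.
\]
This is the product of the rank one estimates of \cite[\S5]{FLM15} for the global normalizing factors and the normalized local operators. See also \cite{JK}, where they are used on an arbitrary unit ball.

\smallskip
Our main technical result is the following.

\begin{theorem}\label{thm:trace}
Let $n\ge2$ and $n'=\max(n-2,1)$. If $m$ is adapted to $(\delta,\nu_0,R)$, then
\begin{multline*}
\sum_{\pi\in\Pi_\delta}m(\lambda_\pi)\tr\pi_f(\tau_{q,\omega})=2\vol(\cX)V_q\pl_\omega(\tau)\int_{i\ka_r}m(\kappa+\nu)\,d\mu_\delta(\nu)\\
+O\bigl(e^{CR}(qT)^\eps q^{n'}\beta(\lambda_0)\cS(\lambda_0)\|\tau\|_1\bigr).
\end{multline*}
\end{theorem}

Note that $q^{n-1}\le V_q\ll q^{n-1+\eps}$. We take $F=\tilde f\otimes\tau_{q,\omega}$ with $\tilde f$ as in Corollary~\ref{cor:ftilde}. Since $\tr\pi(\tilde f)=\tr\pi(f)$, the left-hand side is the trace of $F$ on the cuspidal spectrum. In the next two sections we compare $J(F)$ with each side.

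\section{Bounding the geometric side}\label{sec:geom}

\subsection{Elements close to the center}
For $F\ge0$ put
\[
\cN_u(F)=\int_{\cX_u}\sum_{\gamma\in G(\Q)\smallsetminus Z(\Q)}F(x^{-1}\gamma x)\,dx.
\]
This is unchanged when $F$ is conjugated by $K_\infty K_f$. By reduction theory \cite[\S I.2]{MW95}, the complement of $\cX_u$ has volume $O(e^{-u/C})$, and for $y\in G(\A)$ we have $\cX_uy\subset\cX_{u'}$ with $u'=C(u+\sum_v\log(\|y_v\|\|y_v^{-1}\|))$. Hence
\begin{equation}\label{eq:conj}
\cN_u(F)\le\cN_{u'}\bigl(g\mapsto F(ygy^{-1})\bigr).
\end{equation}
Put $F_R=\mathbf 1_{B_R}\otimes|\tau|\otimes\mathbf 1_{K_q}$.

\begin{lemma}\label{lem:trivial}
We have $\cN_u(F_R)\ll e^{CR}u^{n-1}\|\tau\|_1$.
\end{lemma}

\begin{proof}
The function $F_R$ is dominated by a combination of indicator functions of sets $B_1K_fg$, with coefficients of sum $O(e^{CR}\|\tau\|_1)$. If $x^{-1}\gamma_1x$ and $x^{-1}\gamma_2x$ lie in the same such set, then $\gamma=\gamma_1\gamma_2^{-1}$ satisfies $x^{-1}\gamma x\in B_2K_f$.

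Write a point of the Siegel set as $x=\operatorname{diag}(a_1,\dots,a_n)x_0$, with $a_i/a_{i+1}\gg1$ and $x_0$ in a fixed compact subset of $G_\infty\times K_f$. Then $\gamma$ has integral entries $\gamma_{ij}\ll a_i/a_j$. There are $O(\prod_{i<j}a_i/a_j)$ such matrices. This factor cancels the density of the Haar measure in Iwasawa coordinates, and the remaining integral over $(a_i)$ is $O(u^{n-1})$.
\end{proof}

The next estimate plays the role of the bound for orbital integrals of unbounded functions in \cite{MT}.

\begin{proposition}\label{prop:singular}
We have
\[
\cN_u\Bigl(F_R\prod_{v\mid q\infty}\theta_v^{1-n+\eps}\Bigr)\ll q^\eps e^{CR}u^{n-1}\|\tau\|_1.
\]
\end{proposition}

\begin{proof}
Put $\varpi_p=p$ and $\varpi_\infty=\frac12$. For $j\ge0$ and $\vartheta_v=|\varpi_v|_v^j$, let $S_v$ be the set of $g$ in $G(\Z_p)$, respectively $B_R$, with $\vartheta_v/2<\theta_v(g)\le\vartheta_v$. As $j$ varies, these shells cover the non-central elements. All constants below are uniform in $v$.

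If $\|gx\wedge x\|\le\eta$ for all $x\in\{e_i,e_i+e_{i'}\}$, then $g$ is within $O(\eta)$ of a scalar. So $S_v$ is covered by at most $n^2$ conjugates, under the maximal compact subgroup $K_v$, of
\[
S_v^*=\{g\in S_v:\|(g_{21},\dots,g_{n1})\|\gg\vartheta_v\|g\|\}.
\]
Let $y_v=\operatorname{diag}(\varpi_v^{-j},1,\dots,1)$, let $g\in S_v^*$, and put $g'=y_v^{-1}gy_v$. This conjugation multiplies $g_{21},\dots,g_{n1}$ by $\varpi_v^{-j}$ and does not enlarge the other entries. Hence $g'$ lies in $G(\Z_p)$, respectively $B_{CR}$. Its traceless part $Y$ has norm $\asymp\|g\|$, and the restriction of $Y$ to the hyperplane $x_1=0$ has norm $O(\vartheta_v\|Y\|)$.

For a given $Y\ne0$, the $k\in K_v$ such that $k^{-1}Yk$ has this last property form a set of measure $O(\vartheta_v^{n-1})$. Indeed, the first row of $k^{-1}$ must then lie within $O(\vartheta_v)$ of a longest row of $Y$ in projective space. The average of the indicator function of $y_v^{-1}S_v^*y_v$ under $K_v$-conjugation is therefore $O(\vartheta_v^{n-1})$.

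Let $\Sigma$ be the set of places dividing $q\infty$. We apply \eqref{eq:conj} with $y=(y_v)_{v\in\Sigma}$, average over $\prod K_v$, and use Lemma~\ref{lem:trivial}. This gives
\[
\cN_u\Bigl(F_R\prod_{v\in\Sigma}\mathbf 1_{S_v}\Bigr)\ll e^{CR}u^{n-1}\|\tau\|_1\prod_{v\in\Sigma}C\vartheta_v^{n-1}\bigl(1+\log\vartheta_v^{-1}\bigr)^{n-1}.
\]
Multiply by $\prod\vartheta_v^{1-n+\eps}$ and sum over the shells. Each place contributes a factor $O_\eps(1)$, and the product of these factors is $O(q^\eps)$.
\end{proof}

\subsection{The level}

\begin{lemma}\label{lem:level}
For $g\in K_q$ we have
\[
\int_{K_q}|e_{q,\omega}(k^{-1}gk)|\,dk\ll q^{n'+\eps}\prod_{p\mid q}\theta_p(g)^{1-n+\eps}.
\]
\end{lemma}

\begin{proof}
The integral is the number of fixed points of $g$ on $\mathbb P^{n-1}(\Z/q\Z)$. For $n=2$ the trivial bound suffices. Let $n\ge3$. It is enough to bound the number of fixed points by $2(e+1)p^{(n-2)e+j}$ when $q=p^e$ and $\theta_p(g)=p^{-j}$. This is clear if $j\ge e$.

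Otherwise put $e'=e-j$ and write $g=z_0+p^jY$ with $Y$ non-scalar modulo $p$. After a conjugation, $Y_{21}$ is a unit. For each $z$ the first elementary divisor of $Y-z$ is then a unit, and the second divides the minor $Y_{21}(Y_{33}-z)-Y_{23}Y_{31}$. As $z$ runs modulo $p^{e'}$, so does this minor. Hence the number of eigenvectors of $Y$ modulo $p^{e'}$ is at most
\[
p^{(n-2)e'}\sum_{z\bmod p^{e'}}\gcd(z,p^{e'})\le(e+1)p^{(n-1)e'}.
\]
Each has $p^{nj}$ lifts modulo $p^e$, and each line contains at least $p^e/2$ primitive vectors.
\end{proof}

\subsection{The geometric estimate}

\begin{proposition}\label{prop:geom}
$J(\tilde f\otimes\tau_{q,\omega})$ is equal to the right-hand side in Theorem~\ref{thm:trace}.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:test}(i), $\tilde f(\pm1)=\omega_\infty(\pm1)\int m(\kappa+\nu)\,d\mu_\delta$. Since $\omega$ is trivial on $\Q^\times$,
\[
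\sum_{\gamma\in Z(\Q)}F(\gamma)=2V_q\pl_\omega(\tau)\int m(\kappa+\nu)\,d\mu_\delta.
\]
Let $u$ be a large constant multiple of $R+\log(qT)$. Then the error in (A), and the error from replacing $\vol(\cX_u)$ by $\vol(\cX)$, are $O(\|\tau\|_1T^{-n})$. This is admissible by \eqref{eq:S}. The non-central terms contribute at most $\cN_u(|F|)$. After averaging over $K_q$, this is admissible by Corollary~\ref{cor:ftilde}, Lemma~\ref{lem:level} and Proposition~\ref{prop:singular}.

So the formula holds for $J^u(F),J^{2u}(F),\dots,J^{nu}(F)$. We conclude by interpolation, as in \cite{Ar85}:
\[
J^0(F)=\sum_{j=1}^n(-1)^{j-1}\binom njJ^{ju}(F),
\]
and the coefficients have sum one.
\end{proof}

\section{The spectral side}\label{sec:spec}

We prove Theorem~\ref{thm:trace} by induction on $n$. In \S\ref{sub:upper} we deduce an upper bound from the theorem for the same $n$. In \S\ref{sub:noncusp} we deduce the theorem from this upper bound for smaller $n$.

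\subsection{An upper bound}\label{sub:upper}
Bounds with an exponential weight on the non-tempered spectrum appear in \cite{BM}. The use of several symmetric functions below is a variant of \cite[Lem.~3.1]{MT}.

\begin{proposition}\label{prop:upper}
For $R\ge R_0$,
\[
\sum_{\substack{\pi\in\Pi_\delta\\ \|\nu_\pi'-\nu_0\|\le1/R}}d_\pi\,e^{R\|\Re\nu_\pi\|}\ll\beta(\lambda_0)\bigl(V_qR^{-\ell}+e^{CR}(qT)^\eps q^{n'}T^{-1}\bigr).
\]
\end{proposition}

\begin{proof}
Take $\alpha$ radial and positive on the open unit ball. For $\|\Im\zeta\|\le1$,
\[
\Re\hat\alpha(\zeta)=\int\alpha(x)\cosh\langle\Re\zeta,x\rangle\cos\langle\Im\zeta,x\rangle\,dx\gg e^{\|\Re\zeta\|/2}.
\]
The multiplier $m=\sum_{j=1}^{n!}m_{j,\nu_0}m_{j,\nu_0}^*$ is adapted, and $m(\lambda_\pi)=\sum_j|m_{j,\nu_0}(\lambda_\pi)|^2$ for unitary $\pi$. For $\pi$ in the sum, \eqref{eq:values} gives $z:=\max_w|\Phi(w\lambda_\pi)|\gg e^{R\|\Re\nu_\pi\|/2}$. By Newton's identities, $n!$ complex numbers with power sums $p_j$ are all $O(\max_{j\le n!}|p_j|^{1/j})$. Since $z\gg1$, it follows that $m(\lambda_\pi)\gg z^2\gg e^{R\|\Re\nu_\pi\|}$.

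On the other hand, \eqref{eq:Phi} and \eqref{eq:beta} give
\[
\int m(\kappa+\nu)\,d\mu_\delta\ll\sum_w\int_{i\ka_r}\frac{e^{-2R\|w\kappa-\kappa\|}\beta(w\kappa+w\nu)}{(1+R\|w\nu-\nu_0\|)^N}\,d\nu\ll R^{-\ell}\beta(\lambda_0).
\]
Apply Theorem~\ref{thm:trace} with $\tau$ the unit element, and use \eqref{eq:S}.
\end{proof}

Let $\mu\in\ka_\CC$. The cuspidal $\pi$ with $\lambda_\pi\in W\mu+O(1)$ have boundedly many weights, and $\nu_\pi'$ lies in boundedly many balls of radius $1/R_0$. Taking $R=R_0$, we obtain
\begin{equation}\label{eq:count}
\#\{\pi\text{ cuspidal}:d_\pi\ne0,\ \lambda_\pi\in W\mu+O(1)\}\ll q^{n-1+\eps}(2+\|\mu\|)^\eps\beta(\mu)
\end{equation}
for all $q$ and $\omega$. This is also true, trivially, for $n=1$.

\subsection{The non-cuspidal spectrum}\label{sub:noncusp}
Assume \eqref{eq:count} for all smaller $n$. We treat the residual spectrum of $G$ as a term \eqref{eq:spec} with $M=L=G$. Cover $i\ka_L$ by unit balls with centers $s_0$ in a fixed lattice.

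\begin{lemma}\label{lem:levi}
Count the pairs $(\pi_M,s_0)$ with $\lambda_{\pi_M}+s_0\in W\mu+O(1)$, each weighted by the dimension of the space of vectors of level $q$ and nebentypus $\omega$ in the finite part of $I_{\pi_M}(s_0)$. For every $1\le b<n$ the total is
\[
\ll q^{n'+\eps}(2+\|\mu\|)^\eps\beta(\mu)\Delta_b(\mu)^{b-n}.
\]
\end{lemma}

\begin{proof}
By M{\oe}glin--Waldspurger \cite{MW89}, $\pi_M$ has multiplicity one and is determined by a tuple $(\pi_1,\dots,\pi_k)$ of cuspidal representations of groups $\GL_{n_i}(\A)^1$, with $\sum n_i=n$ and $k\ge2$. Moreover $I_{\pi_M}(s)$ is a subquotient of the representation induced from twists $\pi_i|\det|^{s_i}$ with $|\Re s_i|\le n$.

Let $q_i$ and $\omega_i$ be the conductor and the central character of $\pi_i$. The restriction of the induced representation to $K_f$ does not depend on the $s_i$. For $s_i=0$ it is irreducible and generic, of conductor $\prod q_i$. By newform theory \cite{JPSS,Re}, the weight in the lemma is $O(q^\eps)$, and it vanishes unless $\prod q_i\mid q$ and $\prod\omega_i=\omega$.

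Say $n_1$ is the largest of the $n_i$. There are $O(q^\eps)$ tuples $(q_i)$, and at most $q_2\cdots q_k$ tuples $(\omega_i)$ for each. There are boundedly many ways to distribute the coordinates of $\mu$ into sets $J_1,\dots,J_k$ belonging to the $\pi_i$. Each of them determines $s_0$ and the $\lambda_{\pi_i}$ up to $O(1)$. By \eqref{eq:count}, each contributes
\[
\ll(q(2+\|\mu\|))^\eps\,q_1^{n_1-1}q_2^{n_2}\cdots q_k^{n_k}\;\beta(\mu)\prod_{i\in J_1,\,j\notin J_1}(1+|\mu_i-\mu_j|)^{-1}.
\]
All exponents of the $q_i$ are at most $n'$.

It remains to bound the last product. Consider the equivalence relation on indices generated by $|\mu_i-\mu_j|<(\Delta_b(\mu)-1)/n$. Its classes have at most $b$ elements. At least $n-b$ pairs $(i,j)$ in the product are inequivalent. Indeed, if a class meets both $J_1$ and its complement, every index outside this class gives such a pair. Otherwise all the pairs are inequivalent, and there are at least $n-1$ of them. So the product is $O(\Delta_b(\mu)^{b-n})$.
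\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
By Proposition~\ref{prop:geom}, it suffices to bound \eqref{eq:spec}. Fix $\pi_M$ and a ball $\mathcal B$ with center $s_0$. Write $I=I_{\pi_M}$ and $D=D(\lambda_{\pi_M}+s_0)$, so that $\|\lambda_{\pi_M}\|+\|s_0\|\ll TD$. The representations $I(s)$ are unitary and irreducible.

Choose an orthonormal basis $\{e\}$ of the vectors of level $q$ and nebentypus $\omega$, made of $K_\infty$-isotypic vectors. Then $I(s,f\otimes\tau_{q,\omega})e=c_e(s)e$ for scalars $c_e(s)$. By Proposition~\ref{prop:test}(ii), $\sum_e\sup_{\mathcal B}|c_e|$ is $O(e^{CR}D^{-N}\|\tau\|_1)$ times the weight in Lemma~\ref{lem:levi}. The integrand in \eqref{eq:spec} equals
\[
\int\psi(y)\sum_ec_e(s)\langle\cM(s)M_wv_s,v_s\rangle\,dy,\qquad v_s=I(s,y)e.
\]
For fixed $e$ and $y$ we have
\begin{equation}\label{eq:sigma}
\int_{\mathcal B}|\langle\cM(s)M_wv_s,v_s\rangle|\,ds\le\sum_\sigma\sup_{s\in\mathcal B}\|E_\sigma v_s\|^2\int_{\mathcal B}\|\cM(s)\|_\sigma\,ds.
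\end{equation}
Since $y$ is bounded, the derivatives of $I(s,y)$ in $s$ have bounded operator norm. Sobolev's inequality in $s$, summed over $\sigma$, gives $\sum_\sigma\sup_{\mathcal B}\|E_\sigma v_s\|^2\ll1$. Only vectors $e$ whose $K_\infty$-type has norm $O(T)$ contribute. Applying \eqref{eq:nelson} to powers of the Casimir element of $K_\infty$, conjugated by $y$, we get $\|E_\sigma v_s\|\ll_N(TD/\|\sigma\|)^N$. We use the first bound for $\|\sigma\|\le(TD)^2$ and the second for the other $\sigma$. By (C), the quantity \eqref{eq:sigma} is $O((qTD)^\eps)$.

Now sum over $(\pi_M,s_0)$, applying Lemma~\ref{lem:levi} for $\mu$ in a lattice of $\ka_\CC$. The factor $D^{-N}$ allows us to replace $\mu$ by $\lambda_0$. Thus \eqref{eq:spec} is
\[
\ll e^{CR}(qT)^\eps q^{n'}\|\tau\|_1\,\beta(\lambda_0)\min_b\Delta_b(\lambda_0)^{b-n}.
\]
The minimum is $O(\cS(\lambda_0))$, because $C_0\ge n$ and $\Delta_b(\lambda_0)\ll T$.
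\end{proof}

\section{Conclusion of the proofs}\label{sec:end}

From now on $n\ge3$, so that $q^{n'}\le V_q/q$.

\subsection{Proof of Theorem~\ref{thm:main}}
Put $\Theta=W_\kappa(\nu_0+t\Omega)$. For $\nu\in\ka_{r,\CC}$, the condition $\kappa+\nu\in W(\lambda_0+t\Omega)$ is equivalent to $\nu\in\Theta$. Indeed, it forces $\Re\nu=0$ because $\kappa\perp\ka_r$, and then the paired and unpaired coordinates can be matched separately. Let $R=\max(R_0,\eta\log(qT_*))$, where $\eta>0$ is a small constant.

\smallskip
\emph{The size of the main term.} Put $b_{ij}=1+|\lambda_{0,i}-\lambda_{0,j}|$ if $i,j$ are paired, and $b_{ij}=t+|\lambda_{0,i}-\lambda_{0,j}|$ otherwise. Let $\beta_*=\prod_{i<j}b_{ij}$. On a fixed positive proportion of $\nu_0+t\Omega$ we have $\dist(\nu,\cL)\gg t$, and there the density \eqref{eq:planch} is $\asymp\beta_*$. Hence
\[
\Lambda\asymp V_q\beta_*t^\ell.
\]
For $\nu\in i\ka_r$ put $D_\Theta(\nu)=1+\dist(\kappa+\nu,W(\kappa+\Theta))$. Then
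\begin{equation}\label{eq:betastar}
\beta(\kappa+\nu)\ll\beta_*D_\Theta(\nu)^C,\qquad
\frac{\beta(\kappa+\nu)}{2+\|\kappa+\nu\|}\ll\frac{\beta_*}{T_*}D_\Theta(\nu)^C.
\end{equation}
For the second bound, cancel the denominator against the factor of $\beta$ corresponding to the largest $b_{ij}$, which is $\asymp T_*$.

\smallskip
\emph{The smoothed sum.} Take $\alpha$ radial with $\int_{i\ka_r}\hat\alpha=1$, and put
\[
m=\frac{R^\ell}{|W_\kappa|}\int_\Theta m_{1,\mu}\,d\mu.
\]
We integrate Theorem~\ref{thm:trace} over $\mu$. This gives the formula of that theorem for $m$, with remainder
\begin{equation}\label{eq:rem}
\ll e^{CR}(qT_*)^\eps\|\tau\|_1\frac{V_q}q\,\mathcal I,\qquad\mathcal I=\int_\Theta\beta(\kappa+\mu)\cS(\kappa+\mu)\,d\mu.
\end{equation}
By \eqref{eq:S} and \eqref{eq:betastar}, the integrand is $O(\beta_*/T_*)$. So \eqref{eq:rem} is always $O(\|\tau\|_1\Lambda(qT_*)^{-1+\eps+C\eta})$. This is admissible for $(n,r)=(3,1)$, with $\eta$ small in terms of $\eps$.

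If $(n,r)\ne(3,1)$, we claim that $\mathcal I\ll\beta_*t^{\ell-1}T_*^{-c}$ for a small $c=c(n)>0$. For $t\le T_*^{1-c}$ this follows from the bound just given. Let $t>T_*^{1-c}$. The points within $T_*^{1-2c}$ of $\cL$ form a proportion $O(T_*^{-c})$ of $\Theta$, so their contribution is acceptable. Put $b=1$ if $r=0$, and $b=2$ otherwise. Then $n-b\ge2$. Among any $b+1$ indices there are two which are not paired. At the remaining points we therefore have $\Delta_b(\kappa+\mu)\gg T_*^{1-2c}$, and
\[
\cS(\kappa+\mu)\ll T_*^{2cC_0-2(1-2c)}\le T_*^{-1-c}
\]
if $c$ is small. This proves the claim. For small $\eps$ and $\eta$, the remainder \eqref{eq:rem} is then $O(\|\tau\|_1\Lambda t^{-1}(qT_*)^{-c/2})$.

\smallskip
\emph{Removing the smoothing.} For $\nu\in i\ka_r$ put
\[
\mathcal E(\nu)=\bigl(1+R\dist(\nu,\partial\Theta)\bigr)^{-N}+\bigl(1+R\dist(\nu,\cL)\bigr)^{-N}D_\Theta(\nu)^{-N}.
\]
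We claim that if $\nu\in i\ka_r$, or if $\nu=\nu_\pi$ with $\pi\in\Pi_\delta$, then
\begin{equation}\label{eq:approx}
m(\kappa+\nu)-\mathbf 1_\Theta(\nu)\ll e^{C_1R\|\Re\nu\|}\mathcal E(\nu').
\end{equation}
By \eqref{eq:Phi}, the term of $m(\kappa+\nu)$ indexed by $w\in W$ is
\begin{align*}
&\ll e^{C_1R\|\Re\nu\|-2R\|w\kappa-\kappa\|}\bigl(1+R\dist(w\nu',\Theta)\bigr)^{-2N}\\
&\ll e^{C_1R\|\Re\nu\|}\bigl(1+R\dist(w\nu',i\ka_r)\bigr)^{-N}D_\Theta(\nu')^{-N}.
\end{align*}
If $\Re\nu\ne0$, then $\nu'\in\cL$ and $\nu\notin\Theta$, so \eqref{eq:approx} follows.

Let $\Re\nu=0$. If $w\ka_r\ne\ka_r$, then $w^{-1}$ takes two paired indices to two indices which are not paired. Hence $\dist(w\nu,i\ka_r)\gg\dist(\nu,\cL)$, and the term is $O(\mathcal E(\nu))$. By \eqref{eq:values}, the other terms add up to
\[
R^\ell\int_\Theta\hat\alpha(R(\nu-\mu))\,d\mu=\mathbf 1_\Theta(\nu)+O\bigl((1+R\dist(\nu,\partial\Theta))^{-N}\bigr).
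\]
This proves \eqref{eq:approx}.

The $x$-neighborhood of $\partial\Theta$ has volume $O(x(t+x)^{\ell-1})$. The set $\{D_\Theta\le x\}$ lies in $|W|$ balls of radius $O(t+x)$. A dyadic decomposition therefore gives, for large $N$,
\begin{equation}\label{eq:boundary}
\int_{i\ka_r}\mathcal E(\nu)D_\Theta(\nu)^C\,d\nu\ll t^{\ell-1}/R.
\end{equation}
Cover $i\ka_r$ by balls of radius $1/(C_1R)$ with bounded overlap. On each ball $\mathcal E$ varies by a bounded factor. Apply Proposition~\ref{prop:upper}, with $C_1R$ in place of $R$, at each center $\nu$. By \eqref{eq:betastar}, its right-hand side is $O(V_q\beta_*R^{-\ell}D_\Theta(\nu)^C)$ if $\eta$ is small. Thus \eqref{eq:approx} and \eqref{eq:boundary} give
\[
\sum_{\pi\in\Pi_\delta}d_\pi\,|m(\lambda_\pi)-\mathbf 1_\Theta(\nu_\pi)|+V_q\int|m(\kappa+\nu)-\mathbf 1_\Theta(\nu)|\,d\mu_\delta\ll\frac{V_q\beta_*t^{\ell-1}}R\asymp\frac\Lambda{t\log(qT_*)}.
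\]
Since $|\tr\pi_f(\tau_{q,\omega})|\le d_\pi\|\tau\|_1$ and $|\pl_\omega(\tau)|\le\|\tau\|_1$, the theorem follows.\qed

\subsection{Proof of Corollary~\ref{cor:types}}
If $\lambda_\pi$ is imaginary, then $\pi$ has a weight $\delta(a)$ with $r=0$. For such $\pi$, the number $c_a=\dim(\pi_\infty\otimes\sigma)^{K_\infty}$ is the multiplicity in $\sigma$ of any character of $\{\pm1\}^n$ with $a$ non-trivial components. Thus $c_a=0$ for odd $a$, and $\sum_a\binom nac_a=\dim\sigma$.

We have $x(\tanh\frac{\pi x}2)^{\pm1}=x+O(e^{-x})$ for $x>0$, and $|W_{\delta(a)}|=a!(n-a)!$. So \eqref{eq:planch} gives
\[
\mu_{\delta(a)}(t\Omega)=\binom na\mu_{\delta(0)}(t\Omega)+O(t^{d-2}).
\]
Apply Theorem~\ref{thm:main} to each even $a$, multiply by $c_a/\dim\sigma$, and add.\qed

\subsection{The local Weyl law}
We prove Theorem~\ref{thm:local}. Fix $R\ge R_0$ and $\alpha$ so that $\hat\alpha(R\nu)=\hat h(\nu)$ on $\ka_{r,\CC}$, and apply Theorem~\ref{thm:trace} to $m_{1,\nu_0}$. By assumption $\Delta_1(\lambda_0)\gg T$, so $\cS(\lambda_0)\ll T^{1-n}$. This gives the first term of the remainder.

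By \eqref{eq:values}, $m_{1,\nu_0}(\kappa+\nu)-h_0(\nu)$ is the sum of $\Phi(w(\kappa+\nu))$ over the $w$ with $w\ka_r\ne\ka_r$. There are no such $w$ if $r=0$. Otherwise $y=w(\kappa+\nu')$ satisfies $y_j=-\overline{y_i}$ for some $i\ne j$ which are not paired. But $-\overline{\lambda_{0,i}}$ is a coordinate of $\lambda_0$ with index different from $j$. Hence $\|y-\lambda_0\|\ge\eta T/2$. By \eqref{eq:Phi}, these terms are $O(T^{-N}D(\kappa+\nu)^{-N})$ for every $N$. Proposition~\ref{prop:upper} and \eqref{eq:beta} show that they contribute $O(\|\tau\|_1V_qT^{-N})$ to both sides.\qed

\end{document}
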